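\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{MProposition}{Main Proposition}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\numberwithin{equation}{section}

\def\id{\mathrm{id}}
\def\intset{\operatorname{int}}
\def\e{\varepsilon}
\def\RR{\mathbb R}
\def\cK{\mathcal K}

\title[Discontinuity of the metric entropy]
{Discontinuity of the metric entropy for smooth area preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the metric entropy of area preserving surface diffeomorphisms is not continuous in the $C^\infty$ topology. Every compact oriented surface carries a Bernoulli diffeomorphism which is a $C^\infty$ limit of maps with entropy tending to zero. Moreover, discontinuity points are dense among the maps with a nonhyperbolic periodic point, and so they occur arbitrarily close to the identity.
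\end{abstract}

\maketitle

\section{Introduction}

In 1989 S. Newhouse, building on work of A. Katok and Y. Yomdin, proved that the topological entropy is continuous on the space of $C^\infty$ diffeomorphisms of a compact surface (\cite{N}). For the entropy of an invariant area much less is known. By Pesin's formula it is the integral of the top Lyapunov exponent, so it is upper semicontinuous. R. Ma\~n\'e discovered, and J. Bochi proved, that on a closed surface this integral is continuous in the $C^1$ topology only at Anosov maps and at maps where it vanishes (\cite{Ma}, \cite{Bo}).

Their work leaves open whether the entropy can drop under a smooth perturbation. To our knowledge, no discontinuity point was known in the $C^r$ topology for any $r\ge2$. Smooth discontinuities are known for linear cocycles over a fixed rotation (\cite{WY}), and \cite{BCS} studies the continuity of exponents when the ergodic measure varies. See \cite{V} for a survey. In this paper we show that the Ma\~n\'e--Bochi phenomenon occurs in the $C^\infty$ topology, and that all of the entropy can be lost in the limit.

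H. Hu and A. Talitskaya (\cite{HT}, see also \cite{CHY}) constructed hyperbolic diffeomorphisms near the identity. To remove the last zero exponent they use a long sequence of small perturbations, made in neutral directions, which add up to a rotation by $\pi/2$. Our construction has a loosely similar step, with the opposite purpose. We start with Katok's map (\cite{K}), which is conjugate to its inverse by an involution $R$ coming from the rotation of the torus by $\pi/2$. In the region where the map is neutral, we make small perturbations add up to $R$ itself on a tiny disk. This disk acts as a mirror. An orbit that enters it retraces the $R$-image of its own past, and so closes up. Mirror symmetry is used in a similar way in Wilson's plug (\cite{W}).

Two difficulties have to be overcome. First, the mirror must be exact, since any error is amplified exponentially between two visits. A $C^r$ small perturbation can turn a tiny disk only by a tiny angle, so we amplify the perturbations by passing near saddles. For this we adapt the rescaling of Gonchenko, Turaev and Shilnikov (\cite{GTS}) and of Berger and Turaev (\cite{BT}). Second, most orbits must enter the mirror before they meet the much larger region where the symmetry is broken. We therefore enclose the chaotic sea by saddle connections, as in \cite{Pr} and \cite{BT}. We then prove that an arbitrarily small leak drains all of it, and we focus the outgoing stream on the mirror.

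Our results may be compared with those of \cite{BT}, where a small perturbation near a nonhyperbolic periodic point creates positive entropy. By semicontinuity the entropy cannot jump up. We show that near such a point there are maps at which it jumps down.

\section{Statement of Results}

Let $M$ be a compact connected oriented surface, possibly with boundary, with a smooth normalized area $\mu$. Let $\mathcal D(M)$ be the group of $C^\infty$ diffeomorphisms preserving area and orientation, with the $C^\infty$ topology. If $\chi(z,f)$ is the top Lyapunov exponent, then $h_\mu(f)=\int\chi(z,f)\,d\mu$ (\cite{P}). Denote by $\Pi(f)$ the open set of points near which some positive iterate of $f$ is the identity.

\begin{TheoremA}
There are $f\in\mathcal D(M)$ and a sequence $f_n\to f$ in $\mathcal D(M)$ such that:
\begin{enumerate}
\item $f$ is Bernoulli and has nonzero Lyapunov exponents almost everywhere;
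\item $\mu(\Pi(f_n))\to1$.
\end{enumerate}
In particular, $h_\mu(f_n)\to0$ while $h_\mu(f)>0$.
\end{TheoremA}

\begin{TheoremB}
If $f\in\mathcal D(M)$ has a nonhyperbolic periodic point in the interior of $M$, then every neighborhood of $f$ contains a discontinuity point of $h_\mu:\mathcal D(M)\to\RR$.
\end{TheoremB}

Density cannot be improved to genericity, since a semicontinuous function is continuous on a residual set. We do not claim that the entropy of $f_n$ is exactly zero.

All area preserving maps below preserve orientation. We often \emph{cut off} such a map by multiplying its generating function by a bump function. In this way an embedding of a disk which is $C^r$ close to the identity extends from a smaller disk to a compactly supported map which is $C^r$ close to the identity. A germ with the $r$-jet of the identity extends with arbitrarily small support and arbitrarily small $C^r$ distance to the identity.

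\section{Construction}

Let $A=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ act on $\mathbb T^2$. In orthonormal coordinates $A(x,y)=(e^\kappa x,e^{-\kappa}y)$ with $\kappa>0$. The rotation $R$ by $\pi/2$ conjugates $A$ to $A^{-1}$. Remove the four half-periods, which are fixed by $A$, and divide by $\pm\id$. We get a sphere with four ends, on which $R$ is an involution. Near each end write $x+iy=\sqrt{2u}\,e^{i\theta/2}$. Then $A$ is the time one map of the Hamiltonian $\kappa u\sin\theta$, and $R$ adds $\pi$ to $\theta$.

Take a small $\rho_0>0$ and a $C^\infty$ function $\phi$ such that $\phi=0$ on $(-\infty,0]$, $\phi''>0$ on $(0,\rho_0)$ and $\phi'=1$ on $[\rho_0,\infty)$. Near each end define $\rho$ by $u=\phi(\rho)$, and replace the area form by $\frac12d\rho\wedge d\theta$. Attach the circle $\rho=0$ to the end at the origin. Fill each of the other ends with a point, regarding $(\theta,\rho)$ as symplectic polar coordinates. The result is a closed disk $N$, whose normalized area we also denote by $\mu$.

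Suppose that $\psi$ is flat at $0$ and equals $\phi$ on $[\rho_0,\infty)$. Let $K_\psi:N\to N$ be the time one map of $\kappa\psi(\rho)\sin\theta$ near the ends, and $A$ elsewhere. Then $RK_\psi R=K_\psi^{-1}$.

We use two results of Katok (\cite{K}). First, $K_\phi$ is Bernoulli and has nonzero exponents almost everywhere. (This also follows from \eqref{Qdot} below and the criterion of \cite{KB}.) Second, there is an area preserving diffeomorphism $e$ of $\intset N$ onto an open subset of full measure in $M$ with the following property. If a diffeomorphism $K$ of $N$ tends to the identity at $\partial N$ fast enough, with all derivatives, then $eKe^{-1}$ extends by the identity to a $C^\infty$ diffeomorphism of $M$. We choose $\phi$ sufficiently flat and set $f=eK_\phi e^{-1}$.

Let $\beta$ be a smooth function equal to $1$ on $(-\infty,\rho_0/4]$ and to $0$ on $[\rho_0/2,\infty)$. For small $w>0$ put $\phi_w(\rho)=\phi(\rho-w\beta(\rho))$. Then $\phi_w=0$ on $[0,w]$, and $\phi_w',\phi_w''>0$ on $(w,\rho_0)$. Near $0$ the function $\phi_w$ is a right translate of $\phi$, so it obeys the same flatness bounds. Hence $eK_{\phi_w}e^{-1}\to f$ in $\mathcal D(M)$ as $w\to0$.

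Take $w_n\to0$. The Main Proposition below gives maps $P_n$ such that $f_n=eP_ne^{-1}$ is $1/n$ close to $eK_{\phi_{w_n}}e^{-1}$ in the $C^n$ norm and $\mu(\Pi(f_n))\to1$. Then $f_n\to f$, and
$$h_\mu(f_n)\le\bigl(1-\mu(\Pi(f_n))\bigr)\max\log\|Df_n\|\to0 .$$
This proves Theorem A.

\section{Main Proposition}

Fix a small $w>0$. Let $X$ be $N$ with the four sets $\{\rho<w/2\}$ removed.

\begin{MProposition}
Let $S=K_{\phi_w}$. For any $r\ge1$ and $\e>0$ there is a $C^\infty$ area preserving diffeomorphism $P$ of $N$ such that:
\begin{enumerate}
\item $P=\id$ on $\{\rho\le w/10\}$;
\item $\|P-S\|_{C^r}\le\e$;
\item $\mu(\Pi(P))\ge\mu(X)-\e$.
\end{enumerate}
\end{MProposition}

We first replace $S$ by a map $G$ for which $X$ is bounded by saddle connections. Then we make three perturbations: a mirror $h^{(1)}$, a focusing map $h^{(2)}$ and a leak $h^{(3)}$. Each is chosen after the preceding ones and can be made arbitrarily $C^r$ small.

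\begin{proof}[Proof of Main Proposition]
\emph{Construction of $G$.} Take $\xi$ supported in $(w/10,\rho_0)$ with $\xi(\rho)=\rho-w/2$ on $[w/4,2w]$. Put $H_1=\kappa\xi(\rho)\sin\theta$ near the three filled ends, and also on the part $\rho\ge w/3$ of the collar of $\partial N$. In this collar the circle $C=\{\rho=w/2\}$ consists of two saddles $p^-$, $p^+=Rp^-$ of $H_1$ and two connections from $p^-$ to $p^+$. Let $\Gamma^+$ be the unstable separatrix of $p^+$ that leaves $X$.

In the annulus $w/10<\rho<w/3$ we extend $H_1$, vanishing near $\rho=w/10$, so that it has an embedded chain of saddle connections
$$\Gamma^+,\ \ell_0,\ \dots,\ \ell_d,\ \Gamma^-=R\Gamma^+,\qquad d=r+5,$$
from $p^+$ to $p^-$, with linear saddles at the vertices (see Section 6). Let $o$ be the vertex between $\Gamma^+$ and $\ell_0$. We require that $H_1\circ R=-H_1$ near $\Gamma^+\cup\{o\}$.

For small $s>0$ let $G$ be the time one map of $\kappa\phi_w\sin\theta+sH_1$ near the ends, and $A$ elsewhere. Then $G$ is close to $S$. On $[w/2,\infty)$ the function $\phi_w+s\xi$ is convex and has positive derivative, and it is linear near its zero $w/2$. By Lemma~\ref{examples}, $X$ is an island of $G$ in the sense of Section 5.

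Choose $a\in\ell_0$ close to $o$. Let $\gamma$ be the part of the chain from $p^+$ to $a$. Since $s$ is small, $GRG=R$ on an $R$-invariant neighborhood $\Omega$ of $X\cup\gamma\cup R\gamma$.

\smallskip
\emph{Construction of $h^{(1)}$.} Let $U$ be a small neighborhood of the part of the chain from $Ga$ to $G^{-1}Ra$. Shrink $\Omega$ so that $\Omega\cap U=\emptyset$. The germ of $R$ at $a$ carries $\ell_0$ to $\ell_d$. By Proposition~\ref{germ} there are a map $h^{(1)}$ supported in $U$, an integer $n$ and a small open neighborhood $W$ of $a$ such that
\begin{equation}\label{mirror}
(Gh^{(1)})^n=R\ \text{ on }W,\qquad (Gh^{(1)})^iW\subset U\ \text{ for }0<i<n .
\end{equation}

\smallskip
\emph{Construction of $h^{(2)}$.} Use coordinates at $o$ in which $G(x,y)=(\lambda x,y/\lambda)$ with $0<\lambda<1$. Then $\Gamma^+$ lies on the $x$-axis and $a=(0,c)$. Take $m>2/\e$ and disjoint closed arcs $I_1,\dots,I_m$ in the circle $\Gamma^+/G$. Let $Z_j\subset\Gamma^+$ be a lift, close to $o$, of the closure of the complement of $I_j$. It is a compact arc inside an open fundamental interval.

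For large $k$ let $h^{(2)}_j$ be the translation $(x,y)\mapsto(x,y+\lambda^kc)$ near $Z_j$. We cut it off in a fixed small neighborhood of $Z_j$ which lies in $\Omega$, over that fundamental interval. Then
$$(Gh^{(2)}_j)^k(x,0)=(\lambda^kx,c)\in W\qquad\text{for }(x,0)\in Z_j .$$
The intermediate points lie in $\Omega$, outside the support of $h_j^{(2)}$. The same is true for initial points in a neighborhood $V_j$ of $Z_j$.

\smallskip
\emph{Construction of $h^{(3)}$.} Let $h^{(3)}=\Phi^{\delta/2}$ be given by Proposition~\ref{escape}. It is supported in a thin neighborhood of $C$ and satisfies $Rh^{(3)}R=(h^{(3)})^{-1}$. For small $\delta$, the forward orbit of almost every point of $X$ under $h^{(3)}Gh^{(3)}$ leaves $X$ and shadows a $G$-orbit on $\Gamma^+$. A $G$-orbit on $\Gamma^+$ misses at most one of the arcs $Z_j$. So for some $j$ there is a set $X'\subset X$ with $\mu(X')\ge(1-1/m)\mu(X)$ whose points reach $V_j$ without leaving $\Omega$, and without meeting earlier the support of $h_j^{(2)}$ or its $R$-image.

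\smallskip
Now put
$$T=h^{(3)}h^{(2)}_j,\qquad F=RT^{-1}R\circ G\circ T,\qquad P=F\circ h^{(1)} .$$
Properties (1) and (2) hold by construction. On $\Omega$ we have $P=F$ and $FRF=R$. On $W\cup U$ we have $P=Gh^{(1)}$.

The forward $F$-orbit of a point of $X'$ reaches $W$ inside $\Omega$. By symmetry, the backward $F$-orbit of a point of $RX'$ reaches $RW$ inside $\Omega$. Hence every point of $X'\cap RX'$ lies on an orbit segment $z_0,\dots,z_l$ in $\Omega$ with $z_0\in RW$ and $z_l\in W$. Since $FRF=R$, the sequence $Rz_l,\dots,Rz_0$ is also an orbit segment in $\Omega$, and $Rz_0\in W$. By \eqref{mirror},
\begin{equation}\label{echo}
z_0\xrightarrow{P^l}z_l\xrightarrow{P^n}Rz_l\xrightarrow{P^l}Rz_0\xrightarrow{P^n}z_0 .
\end{equation}
The same holds for all points near $z_0$. Thus $X'\cap RX'\subset\Pi(P)$. This set has measure at least $(1-2/m)\mu(X)$, which gives (3).
\end{proof}

\section{Escape from an Island}

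Replace each half-period of $\mathbb T^2$ by the circle $u=0$, using $(\theta,u)$ as smooth coordinates, and divide by $\pm\id$. We get a compact surface $\Sigma$ with four boundary circles. Its interior carries the flat norm $|\cdot|$ and the quadratic form $Q=dx^2-dy^2$. The frame $\pm(\partial_x,\partial_y)$ extends the tangent bundle of the interior to a bundle over $\Sigma$, which we call the flat bundle.

Near the boundary the flat metric is $\frac u2(d\theta^2+(d\log u)^2)$. A diffeomorphism of $\Sigma$ has there the form $(\theta,u)\mapsto(\alpha_1,u\alpha_2)$ with $\alpha_1,\alpha_2$ smooth and $\alpha_2>0$. So its derivative extends continuously to the flat bundle, and the extension depends continuously on the diffeomorphism in the $C^2$ topology.

Near a compact arc of a saddle connection of an area preserving map $G$ there are coordinates $(t,E)$ in which the area form is $\pm dt\wedge dE$, the connection is $\{E=0\}$, and $G(t,E)=(t+1,E)$. Indeed, the local orbit space is an annulus, and we may take Darboux coordinates along its central circle. We call them \emph{time-energy coordinates}, and use them for $|t|\le3$.

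\begin{Definition}
An \emph{island} of $G$ is a compact invariant domain $X$, identified with $\Sigma$ by a diffeomorphism, such that:
\begin{enumerate}
\item[(a)] each boundary circle consists of two fixed saddles $p^-,p^+$ and two invariant connections from $p^-$ to $p^+$;
\item[(b)] $Q(DGv)>Q(v)$ for every nonzero $v$ in the flat bundle;
\item[(c)] each connection has time-energy coordinates with $X=\{E\ge0\}$ in which, at $E=0$, the slope $d\log E/dt$ is finite and positive on $E^u$, and finite and negative on $E^s$.
\end{enumerate}
\end{Definition}

Here $E^u\oplus E^s$ is the continuous uniformly hyperbolic splitting of the flat bundle which (b) provides by the quadratic form criterion (\cite{L}). The form $Q$ is positive on $E^u$ and negative on $E^s$. By recurrence to compact subsets of $\intset X$, we have $\chi(z,G)>0$ almost everywhere on $X$.

Fix a boundary circle $C$. Let $\Gamma^+$ be the unstable separatrix of $p^+$, and $\Gamma^-$ the stable separatrix of $p^-$, that lie outside $X$.

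\begin{Proposition}\label{escape}
There is a Hamiltonian flow $\Phi^t$, supported in any given neighborhood of $C$, with the following properties for $G_\delta=\Phi^{\delta/2}G\Phi^{\delta/2}$.
\begin{enumerate}
\item For all small $\delta>0$, almost every point of $X$ leaves $X$ under both forward and backward iteration of $G_\delta$.
\item After leaving $X$, a forward orbit follows $C$ to $p^+$ and then shadows a $G$-orbit through any given compact initial arc of $\Gamma^+$. The error tends to zero uniformly as $\delta\to0$. The same holds for backward orbits and $\Gamma^-$.
\end{enumerate}
For the map $G$ of Section 4 we may also require $R\Phi^tR=\Phi^{-t}$.
\end{Proposition}

\begin{proof}
Take an even function $\zeta\ge0$ supported in $(-1,1)$ with $\sum_k\zeta(t+k)=1$. Then $\int\zeta=1$. Near both connections put $H=\int_0^t\zeta$. Extend $H$ near the rest of $C$ by the constants $\pm1/2$, and cut it off away from $C$. Let $\Phi^t$ be its flow. In Section 4 the time-energy coordinates on the two connections correspond under $R$, with $t$ changing sign. So there we may take $H\circ R=-H$.

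The island lies to the left of one connection and to the right of the other. Hence near $C$ the flow is $\dot t=0$, $\dot E=-\zeta(t)$ along one connection $L_1$, and $\dot t=0$, $\dot E=\zeta(t)$ along the other connection $L_2$. For $t\in[-2,-1)$ and small $|E|$ we get
\begin{equation}\label{shift}
G_\delta^4(t,E)=(t+4,E-\delta)\ \text{ on }L_1,\qquad
G_\delta^4(t,E)=(t+4,E+\delta)\ \text{ on }L_2 .
\end{equation}
Near the rest of $C$ we have $G_\delta=G$. Thus a forward orbit leaves $X$ only along $L_1$, and it then has $-\delta\le E<0$. It passes $p^+$ on the outer side, which gives (2). Backward orbits leave along $L_2$ in the same way.

Let $\Lambda_\delta$ be the compact set of points whose full orbit lies in $X$. By area preservation, the set of points whose forward (or backward) orbit lies in $X$ has the same measure as $\Lambda_\delta$. So (1) means that $\mu(\Lambda_\delta)=0$.

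By (a) there is a compact set $Y\subset\intset X$, independent of small $\delta$, which is visited infinitely often by every forward orbit in $X$ that does not converge to a boundary saddle. Indeed, such an orbit cannot stay in a thin collar, since it is carried toward $p^+$ and then away from the boundary. Let $Y'\subset\intset X$ be the closed flat $\eta$-neighborhood of $Y$, for a small $\eta>0$. Let $\cK$ be the cone field of Lemma~\ref{cones}.

Suppose that $\mu(\Lambda_\delta)>0$. By that lemma the exponents are nonzero almost everywhere on $\Lambda_\delta$, and at almost every point of $\Lambda_\delta\cap Y$ the unstable direction is interior to $\cK$. An invariant set with nonzero exponents contains almost every point of the local unstable manifold of almost every one of its points (\cite{P}). As $\Lambda_\delta$ is closed, it contains an open arc $\gamma\subset Y'$ tangent to $\cK$, and some point $z\in\gamma$ returns to $Y$ infinitely often.

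The iterates of $\gamma$ stay in $\intset X$. Indeed, $E$ is strictly monotone along them where they enter the window of $L_1$, because they are tangent to $\cK$ there. So a point sent to $C$ would have neighbors in $\gamma$ that are sent out of $X$.

Take a large $n$ with $G_\delta^nz\in Y$. If $G^n_\delta\gamma$ lay in the $\eta$-ball around $G_\delta^nz$, it would be tangent to $\cK$ and so would have bounded length. This contradicts the expansion in Lemma~\ref{cones}. Hence $\Lambda_\delta\cap Y'$ contains an arc of length $\eta$ tangent to $\cK$. On compact subsets of $\intset X$ the map $G_\delta$ tends to $G$. So a bounded number of further iterations gives an arc $\gamma'\subset\Lambda_\delta$, tangent to $\cK$, of any length fixed in advance. It lies in a compact subset of $\intset X$ that does not depend on $\delta$.

Consider the stable separatrix of $p^-$ for $G$ that lies in $X$. It is tangent to $E^s$ and has infinite length. Its lifts to $\RR^2$ form $1$-Lipschitz graphs over the whole $y$-axis, one through each point of a translate of the lattice. A lift of $\gamma'$ is a graph over an interval of the $x$-axis, with Lipschitz constant bounded away from $1$ from above. If $\gamma'$ is long enough, this lift crosses the graph through a lattice point near its middle. So $\gamma'$ crosses a fixed compact arc of the separatrix, away from its own endpoints and at an angle bounded below.

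For small $\delta$ it therefore also crosses the stable separatrix of $p^-$ for $G_\delta$. The points of $\gamma'$ just on one side of the crossing pass close to $p^-$ and then follow $L_1$ with $0<E<\delta$. By \eqref{shift} they leave $X$. This contradicts $\gamma'\subset\Lambda_\delta$.
\end{proof}

\begin{Lemma}\label{cones}
There is a continuous field $\cK$ of closed cones around $E^u$, on which $Q$ is positive, and there are $c>0$, $\tau>1$ with the following property. Let $Y'\subset\intset X$ be compact and let $\delta$ be small. Take an orbit segment of $G_\delta$ of length $n\ge1$ in $\intset X$ that starts in $Y'$. Suppose that it ends in $Y'$, or near $C$ with $t\in[-2,-1)$. Then $DG_\delta^n$ maps $\cK$ into its interior and $|DG^n_\delta v|\ge c\tau^n|v|$ for $v\in\cK$.
\end{Lemma}

\begin{proof}
Take a narrow cone field which is strictly invariant and is expanded by $DG$ in an adapted norm. By (c), for $|t|\le3$ and small $E$, the slopes of $\cK$ lie in a compact subset of $(0,\infty)$ and those of $E^s$ lie in a compact subset of $(-\infty,0)$. In this region
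$$|v|^2\asymp E\,dt(v)^2+E^{-1}dE(v)^2 .$$

Fix a large $B$. Call a passage \eqref{shift} \emph{close} if it starts with $E\le B\delta$. Outside close passages, the derivative of $\Phi^{\delta/2}$ on the flat bundle differs from the identity by $O(1/B)+O(\delta)$. So invariance and expansion persist there.

Let $v\in\cK$ at the start of a close passage, and let $v'$ be its image at the end, where the energy is $E'>0$. By \eqref{shift}, $v$ and $v'$ have the same components $dt$ and $dE$. So $v'$ has positive slope, and its angle with $E^s$ is bounded below. Also
$$|v'|^2\asymp E'dt^2+dE^2/E'\ge2|dt\,dE|\asymp|v|^2 .$$
Hence a fixed number of iterations of $DG$ brings $v'$ into the interior of $\cK$ and makes up for the bounded loss in norm. Since $E'\le(B+1)\delta$, for small $\delta$ these iterations take place close to $C$, outside $Y'$, where $G_\delta=G$.
\end{proof}

\begin{Lemma}\label{examples}
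The domain $X$ of Section 4 is an island of $G$. So is a domain on which the map is induced on $\Sigma$ by a linear automorphism $(e^\kappa x,e^{-\kappa}y)$ fixing the half-periods. Islands persist under $C^5$ small area preserving perturbations for which the boundary circles persist and remain $C^5$ close.
\end{Lemma}

\begin{proof}
Put $\psi=\phi_w+s\xi$ and identify $X$ with $\Sigma$ by $u=\psi(\rho)$. Near the ends the Hamiltonian vector field becomes $\nu(u)(x\partial_x-y\partial_y)$, where $\nu=\kappa\psi'(\rho)$. The function $\nu$ is positive, nondecreasing, and constant near $u=0$. Along the variational equation, a vector $v=(v_1,v_2)$ satisfies
\begin{equation}\label{Qdot}
\tfrac12\tfrac{d}{dt}Q(v)=\nu(u)(v_1^2+v_2^2)+\nu'(u)(xv_1+yv_2)^2>0 .
\end{equation}
This gives (b). Near $u=0$ the flow is linear, so (a) holds, and $E^u,E^s$ are the coordinate axes at $u=0$. Take $t=(2\nu(0))^{-1}\log|x/y|$ and $E$ proportional to $|xy|$. The slopes in (c) are then $\pm2\nu(0)$. The linear case is the case of constant $\nu$.

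For a perturbation, change the identification with $\Sigma$ by a diffeomorphism close to the identity. Conditions (a) and (b) are open, and the splitting varies continuously. At $E=0$ the slopes depend only on the splitting, the $2$-jet of $t$ along the connection and the $1$-jet of the area form. So (c) is open as well.
\end{proof}

\section{Orbits with a Prescribed Germ}

A \emph{chain} for a map $G$ is an embedded oriented path or loop made of saddle connections. We require that near each vertex $G(x,y)=(\lambda x,y/\lambda)$ in area preserving coordinates, with the same $\lambda\in(0,1)$ at all vertices.

Any embedded oriented path or loop with transverse corners is a chain for a map close to the identity. Indeed, at each corner take coordinates in which the incoming edge lies on the $x$-axis and the outgoing edge on the $y$-axis, and take the Hamiltonian $-xy$. Extend it along each edge so that it vanishes there with nonzero differential. The signs at the two ends agree, because the flow follows the orientation at both. Now take the time $s$ map for small $s$.

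\begin{Proposition}\label{germ}
Let $\ell_0,\dots,\ell_d$ be a chain for $G$ with $d=r+5$. Let $a\in\ell_0$ and $a'\in\ell_d$, and let $\Theta$ be an area preserving germ taking $(\ell_0,a)$ to $(\ell_d,a')$. Let $U$ be a neighborhood of the part of the chain from $Ga$ to $G^{-1}a'$. Then there are an integer $n$ and a $C^\infty$ area preserving map $h$, supported in $U$ and arbitrarily $C^r$ close to the identity, such that $(Gh)^n=\Theta$ near $a$ and $(Gh)^ia\in U$ for $0<i<n$.
\end{Proposition}

\begin{proof}
Choose $z_i\in\ell_i$ with $z_0=Ga$ and $z_d=G^{-1}a'$. The map $h$ will be supported in small disks around the $z_i$ which miss the other points of their orbits. We have to realize the germ $\widetilde\Theta=G^{-1}\Theta G^{-1}$ from $z_0$ to $z_d$.

\smallskip
\emph{Rescaling.} For $i<d$, pull back to $z_i$, by an iterate of $G$, the coordinates of the vertex at the end of $\ell_i$. At $z_d$ take any area preserving coordinates in which $\ell_d=\{y=0\}$. Write $z_i=(x_i,0)$. For $i>0$ let $(0,y_i)$ be a backward iterate of $z_i$ in the chart of the vertex at the start of $\ell_i$. The iterate of $G$ carrying this point to $z_i$ preserves area, so it has the form
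$$(x,y)\mapsto\bigl(\alpha_i(y)+O(x),\ -x/\alpha_i'(y)+O(x^2)\bigr).$$
Put $\e=\lambda^k$. In $k$ steps near that vertex the point $(x,\e\eta)$ goes to $(\e x,\eta)$. So in the coordinates $(x,\eta)$, where $y=\e\eta$, the passage from near $z_{i-1}$ to near $z_i$ converges in $C^\infty$, as $k\to\infty$, to
$$(x,\eta)\mapsto\bigl(\alpha_i(\eta),\,-x/\alpha_i'(\eta)\bigr).$$

Put $\eta_i^+=y_{i+1}$ for $i<d$, $\eta_i^-=-x_{i-1}/\alpha_i'(y_i)$ for $i>0$, and $\eta_0^-=\eta_d^+=0$. For small $\sigma>0$ define charts near $z_i$ by
$$\iota_i^\pm(\bar x,\bar y)=\bigl(x_i+\sigma\bar x,\ \e(\eta_i^\pm+\sigma\bar y)\bigr).$$
Let first $\e\to0$ and then $\sigma\to0$. Read from $\iota_{i-1}^+$ to $\iota_i^-$, the passage converges to a linear map
$$M_i(\bar x,\bar y)=(b_i\bar y,\,-\bar x/b_i+e_i\bar y),\qquad b_i=\alpha_i'(y_i)\ne0 .$$
Read from $\iota_0^-$ to $\iota_d^+$, the germ $\widetilde\Theta$ converges to a diagonal matrix $\Delta\in SL(2,\RR)$, because it preserves $\{y=0\}$.

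Given polynomials $q_i$ of degree at most $r$, define $h$ near $z_i$ by cutting off the map
$$(x,y)\mapsto\Bigl(x,\ y+\e\bigl[\eta_i^+-\eta_i^-+\sigma q_i\bigl((x-x_i)/\sigma\bigr)\bigr]\Bigr).$$
Read from $\iota_i^-$ to $\iota_i^+$, it is $V_i(\bar x,\bar y)=(\bar x,\bar y+q_i(\bar x))$. For fixed $\sigma$ and bounded $q_i$ we have $\|h-\id\|_{C^r}=O(\e)$. The orbit of $z_0$ stays close to the unperturbed orbits of the $z_i$. So it remains in $U$ and meets each disk once.

\smallskip
\emph{Matching the jets.} Consider the map which sends $(q_0,\dots,q_d)$ to the $r$-jet at $0$ of
\begin{equation}\label{word}
V_dM_d\cdots V_1M_1V_0 .
\end{equation}
Its target is the manifold of $r$-jets at $0$ of area preserving maps, with arbitrary value at $0$. We claim that it takes the value $\Delta$ at a point where it is a submersion.

Take $q_i(\bar x)=c_i\bar x$. Let $l_i,l_i'$ be the two components of the linear map $M_iV_{i-1}\cdots M_1V_0$, which is the identity for $i=0$. Since $l_{i+1}=b_{i+1}(l_i'+c_il_i)$, we can choose $c_0,\dots,c_r$ so that $l_0,\dots,l_{r+1}$ are pairwise independent. Put $c_{r+1}=0$.

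Each $M_i$ is a lower unipotent matrix times an antidiagonal one. So the product of the last four factors $V_iM_i$ is an arbitrary product of unipotent matrices of the types lower, upper, lower, upper, times a fixed diagonal matrix. Such products fill $SL(2,\RR)$. Hence we can choose $c_{r+2},\dots,c_{r+5}$ so that \eqref{word} equals $\Delta$.

The tangent space to the jet manifold at $\Delta$ consists of the polynomial Hamiltonians of degree at most $r+1$, modulo constants. Varying $q_i$ produces all such polynomials in $l_i$. For $j\le r+1$, the $j$th powers of $r+2$ pairwise independent linear forms span the homogeneous polynomials of degree $j$. This proves the claim.

By the implicit function theorem, for small $\sigma$ and then all small $\e$, there are nearby polynomials $q_i$ for which the actual composition has the same $r$-jet as $\widetilde\Theta$. The remaining error is a germ at $z_d$ with the $r$-jet of the identity. We cut it off and compose it with $h$.
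\end{proof}

\section{Density of Discontinuity Points}

Fix $r\ge5$. A \emph{word} is a finite composition of shears $(x,y+q(x))$ and $(x+q(y),y)$ of $\RR^2$, with $q\in C^r$. Area preserving affine maps are words. Every word is a composition of maps $(x,y)\mapsto(y,-x+q(y))$, since the one with $q=0$ has order four. We use three known results.

\begin{enumerate}
\item[(i)] Words with polynomial $q$ are dense among the smooth area preserving diffeomorphisms of $\RR^2$, for $C^\infty$ convergence on compact sets (\cite{T}).
\item[(ii)] A map in $\mathcal D(M)$ with an elliptic periodic point is a limit of maps $f_1$ with $\Pi(f_1)\ne\emptyset$ (\cite{GT}, \cite{GTS}).
\item[(iii)] There is a smooth area preserving map $F_0$ of a planar disk with an invariant domain on which it is smoothly conjugate to the map of $\Sigma$ induced by a linear automorphism as in Lemma~\ref{examples} (\cite{BT}, Section 3). If an area preserving $F_1$ is $C^{r+8}$ close to $F_0$, then there is a $C^r$ small shear $V$ such that the four boundary circles of saddle connections persist for $VF_1$ and remain $C^r$ close. Moreover, $VF_1$ is a $C^r$ limit of $C^\infty$ area preserving maps for which these circles persist and converge in $C^r$ (\cite{BT}, Propositions 2.1, 2.2 and 2.5).
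\end{enumerate}

\begin{proof}[Proof of Theorem B]
A small perturbation makes the periodic point elliptic. By (ii) we may then assume that $f^p=\id$ on a disk $B$ whose first $p$ iterates are disjoint. For $g$ supported in $B$, the first return map of $fg$ to $B$ is $g$. Since $r$ is arbitrary, it suffices to find such a $g$, as $C^r$ close to the identity as we wish, for which $fg$ is a discontinuity point.

\smallskip
\emph{A model with two mirrors.} By (i) and (iii) there are a word $G$ with four persistent circles and smooth maps $G_j\to G$ in $C^r$ for which the circles persist. By Lemma~\ref{examples} they bound islands $X_j$ of $G_j$. Let $C$ be the outer circle for $G$ and $\widehat X$ the disk it bounds.

Cover a fundamental interval of each of $\Gamma^+$ and $\Gamma^-$, close to the saddle, by finitely many compact arcs, each shorter than a fundamental interval. Let $m$ be the number of pairs $(Z^+,Z^-)$ of such arcs. For each pair, let $\Xi$ be the union of $\widehat X$, the initial arc of $\Gamma^+$ ending with $G^{-1}Z^+$, and the initial arc of $\Gamma^-$ ending with $Z^-$. Then $Z^+\cap\Xi=\emptyset$ and $Z^-\cap G\Xi=\emptyset$. Choose closed disks $D_0,D_+,D_-$ which are neighborhoods of $\Xi,Z^+,Z^-$, with
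$$D_+\cap D_0=\emptyset,\qquad D_-\cap GD_0=\emptyset .$$

Now let $R$ be the rotation by $\pi$ about a distant point. By Lemma~\ref{patch} there is a word $F$ such that
\begin{equation}\label{model}
F=G\ \text{near }D_0,\quad F=RG^{-1}R\ \text{near }RGD_0,\quad F=R\ \text{near }D_+\cup RD_- .
\end{equation}
Indeed, these four disks are disjoint, and so are their images $GD_0$, $RD_0$, $RD_+$, $D_-$. Let $D$ be a disk containing all of them in its interior.

Approximate $F$ by smooth words and correct these near the four disks by cutting off. We get smooth maps $F_j\to F$ in $C^r$ which satisfy \eqref{model} with $G_j$ in place of $G$. Fix $j$ so large that two conditions hold. First, Lemma~\ref{realize} applies to $F_j$ for each of the $m$ pairs. Second, given a $G_j$-orbit on each of the two outer separatrices, there is a pair for which the outgoing orbit stays in $\intset D_0$ until it enters $\intset D_+$, and the incoming orbit has a point in $\intset D_-$ from which on it stays in $\intset D_0$. The second condition holds for $G$, and it persists by compactness and the continuity of local invariant manifolds.

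\smallskip
\emph{The leak.} Apply Proposition~\ref{escape} to $G_j$ and its outer circle. Denote the resulting maps by $G_{j,\delta}$. Let $F_{j,\delta}$ be obtained from $F_j$ by using $G_{j,\delta}$ on $D_0$ and $RG_{j,\delta}^{-1}R$ on $RG_jD_0$. Then $F_{j,\delta}\to F_j$ in $C^\infty$.

For small $\delta$ there is a pair such that a subset of $X_j$ of relative measure at least $1/m$ lies on $G_{j,\delta}$-orbit segments $z_0,\dots,z_l$ with
$$z_0\in\intset D_-,\qquad z_0,\dots,z_{l-1}\in\intset D_0,\qquad z_l\in\intset D_+ .$$
The same pair serves along a sequence $\delta\to0$. As in \eqref{echo}, the $F_{j,\delta}$-orbit continues with $Rz_l,\dots,Rz_0,z_0$. So these segments lie in $\Pi(F_{j,\delta})$.

Let $g$ and $\iota$ be given by Lemma~\ref{realize} for this $F_j$. Put $g_\delta=g\circ\iota F_j^{-1}F_{j,\delta}\iota^{-1}$, where the second factor is extended by the identity. Set $f_0=fg$, $f_\delta=fg_\delta$ and $Y=\iota X_j$. Then $f_\delta\to f_0$ in $\mathcal D(M)$, and $\chi(\cdot,f_0)>0$ almost everywhere on $Y$. Along our sequence $\mu(Y\cap\Pi(f_\delta))$ is bounded below. Hence
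$$\int_{\Pi(f_\delta)}\chi(z,f_0)\,d\mu\ge c>0 .$$

\smallskip
\emph{The drop in entropy.} Take a metric with area $\mu$ and put $\chi_k(z,f)=k^{-1}\log\|Df^k(z)\|\ge0$. The set $\Pi(f_\delta)$ is invariant and the exponents of $f_\delta$ vanish on it. By subadditivity,
$$h_\mu(f_\delta)\le\int_{M\setminus\Pi(f_\delta)}\chi_k(z,f_\delta)\,d\mu
\le h_\mu(f_0)-c+\|\chi_k(\cdot,f_\delta)-\chi(\cdot,f_0)\|_{L^1}.$$
Let $\delta\to0$ along the sequence, and then let $k\to\infty$. We get $\limsup h_\mu(f_\delta)\le h_\mu(f_0)-c$.
\end{proof}

\begin{Lemma}\label{patch}
Let $D_1,\dots,D_k$ be disjoint closed $C^1$ disks, and let $F_i$ be words such that the disks $F_iD_i$ are disjoint. Then some word equals $F_i$ near $D_i$ for every $i$.
\end{Lemma}

\begin{proof}
By isotopy extension and Moser's theorem, any finite system of disjoint disks can be moved by an area preserving diffeomorphism so that their projections to the $x$-axis are disjoint. By (i) a word does the same. Composing on both sides with such words, we may assume that the $D_i$ have disjoint projections, and so do the $F_iD_i$.

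For either system, a vertical shear followed by a horizontal one translates the $i$th disk by $(iL,iL)$, where $L$ is large. It remains to apply the translated word $F_i$ to the $i$th translated disk, for $i=1,\dots,k$ in turn. For this, cut off each of its functions $q$ outside an interval around $iL$ whose length does not depend on $L$. For large $L$ the resulting word does not move the other disks.
\end{proof}

\begin{Lemma}\label{realize}
Let $F$ be a word, let $D\subset\intset D'$ be closed disks, and let $\mathcal U$ be a $C^r$ neighborhood of the identity. Let $F'$ be a smooth area preserving map which is sufficiently $C^r$ close to $F$ on $D'$. Then there are a smooth area preserving $g\in\mathcal U$ supported in $B$, a chart $\iota$ with constant Jacobian and values in $B$, and an integer $n$, such that
$$g^n\iota=\iota F'\ \text{ on }D,\qquad g^i(\iota D)\cap\iota D'=\emptyset\ \text{ for }0<i<n .$$
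\end{Lemma}

\begin{proof}
Write $F$ as the composition of the maps $(x,y)\mapsto(y,-x+q_i(y))$, $i=1,\dots,m$, in this order. We may assume that the $q_i$ have compact support. Take a map close to the identity and supported in $B$ which has a closed chain with $m(r+6)$ vertices. Mark every $(r+6)$th vertex, and index the marked vertices by $i$ modulo $m$. Near the $i$th one choose a point $(c_i,0)$ on the incoming edge and a point $(0,d_i)$ on the outgoing edge.

By Proposition~\ref{germ}, after a small perturbation some iterate carries $(0,d_i)$ to $(c_{i+1},0)$ with the germ
$$(x,\ d_i+y)\mapsto(c_{i+1}+y,\ -x).$$
Put $\e=\lambda^k$ and $\iota_i(\bar x,\bar y)=(c_i+\sigma\bar x,\ \e(d_i+\sigma\bar y))$. Take $\sigma$, and then $\e$, so small that the successive images of $D'$ lie where these formulas hold. After $k$ steps near the vertex and the above iterate, the point $\iota_i(\bar x,\bar y)$ arrives at $(c_{i+1}+\sigma\bar y,\,-\e(c_i+\sigma\bar x))$. On arrival apply
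$$(x,y)\mapsto\Bigl(x,\ y+\e\bigl[c_i+d_{i+1}+\sigma q_i\bigl((x-c_{i+1})/\sigma\bigr)\bigr]\Bigr),$$
cut off in a fixed small disk. The result is exactly $\iota_{i+1}(\bar y,\,-\bar x+q_i(\bar y))$. So one turn around the chain realizes $F$ in the chart $\iota=\iota_1$.

These perturbations are $O(\e)$ in $C^r$, uniformly for $q_i$ in a $C^r$ bounded set. So we may fix $\e$ and then replace the $q_i$ by smooth functions which are as $C^r$ close to them as we wish. This realizes a smooth word $\widetilde F$ close to $F$. Finally, cut off $\widetilde F^{-1}F'$ between $D$ and $D'$, transfer it by $\iota$, and precompose with it. Since $\iota$ is now fixed, this last perturbation is $C^r$ small when $\widetilde F$ and $F'$ are close enough to $F$.
\end{proof}

\end{document}
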